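\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{plain}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}

\newcommand{\Nb}{\mathbb N}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Prob}{Prob}
\numberwithin{equation}{section}

\begin{document}

\title[Amenable actions of hyperbolic groups]{Borel asymptotic dimension and hyperfiniteness of amenable actions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

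\begin{abstract}
We show that the action of a non-elementary hyperbolic group $G$ on its Gromov boundary has Borel asymptotic dimension exactly $\dim\partial G+1$, and that so does every topologically amenable action of $G$ on a compact metrizable space. In particular, all these actions are hyperfinite. More generally, among Borel actions of $G$ with amenable stabilizers, we characterize those of finite Borel asymptotic dimension. We also prove that every acylindrical action of a countable group on a countable hyperbolic graph induces a measure-hyperfinite equivalence relation on the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Amenable countable Borel equivalence relations are hyperfinite outside a null set, for any given probability measure \cite{CFW}. Whether the null set can be dispensed with is a central open problem of the subject \cite{JKL}. Much of the recent progress on it rests on the \emph{Borel asymptotic dimension} of Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST}, whose finiteness implies hyperfiniteness.

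Boundary actions are the basic amenable actions of non-amenable groups. Adams \cite{Adams} proved that the action of a hyperbolic group $G$ on $\partial G$ is amenable. Its hyperfiniteness was established for free groups in \cite{DJK}, for cubulated groups in \cite{HSS}, and in general by Marquis and Sabok \cite{MS}. Naryshkin and Vaccaro \cite{NV} then obtained the stronger conclusion
\[
\asdim_B(G\acts\partial G)\le 2M_{5\delta}^2-1,
\]
where $M_{5\delta}$ is the size of a ball of radius $5\delta$ in a $\delta$-hyperbolic Cayley graph of $G$. Our first result replaces this bound with the exact value.

\begin{theoremi}\label{thm:A}
If $G$ is a non-elementary hyperbolic group, then
\[
\asdim_B(G\acts\partial G)=\asdim G=\dim\partial G+1 .
\]
\end{theoremi}

The second equality is the theorem of Buyalo and Lebedeva \cite{BL}. The first one turns out to depend only on amenability. The relevant notion is \emph{u-amenability} (Definition \ref{def:amen}), introduced in \cite{NV2}; a closely related one appears in \cite{ET}.

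\begin{theoremi}\label{thm:B}
Let $G\acts X$ be a Borel action of a hyperbolic group with amenable stabilizers. The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item The Schreier graph of the action is u-amenable.
\item $\asdim_B(G\acts X)<\infty$.
\item $\asdim_B(G\acts X)\le\dim\partial G+1$.
\end{enumerate}
If they hold, $G$ is non-elementary and $X\ne\emptyset$, then there is equality in (3). All of this applies to every topologically amenable action of $G$ on a compact metrizable space.
\end{theoremi}

The equivalence of (1) and (2) also holds for all Borel graphs of bounded degree with uniformly hyperbolic components (Theorem \ref{thm:graphs}). For acyclic graphs, the implication from (1) to (2) is due to Naryshkin and Vaccaro \cite[Theorem 5.2]{NV2}. They deduced from it the analogues of the next result for free actions of virtually free groups.

\begin{theoremi}\label{thm:C}
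Let $G\acts X$ be a Borel action of a hyperbolic group with amenable stabilizers, and let $E$ be its orbit equivalence relation.
\begin{enumerate}[label=(\arabic*)]
\item $E$ is hyperfinite if and only if it is amenable and Borel bounded.
\item If the action is continuous and $X$ is a $\sigma$-compact Polish space, then $E$ is hyperfinite if and only if it is measure-hyperfinite.
\end{enumerate}
\end{theoremi}

The argument of \cite{NV} follows geodesic rays towards a boundary point. In an abstract amenable action no such point is given. Modulo a null set one can select one or two of them \cite{Adams,Kai04}, but this can fail in the Borel setting, even for trees (see the discussion in \cite{NV2}). We use instead an almost invariant measure, and move each vertex so as to decrease its average distance from that measure. Nearby trajectories which keep moving pass through a common small ball, and those which stop do so near a single geodesic. This plays the role of the partial orientations of trees in \cite{NV2}.

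One can also keep the boundary and weaken the assumption on the group. Hyperfiniteness is known for curve graphs \cite{PS}, for relatively hyperbolic groups \cite{Karp}, and for acylindrical actions on trees \cite{KOSS}. Oyakawa \cite{Oya} showed that each countable acylindrically hyperbolic group has \emph{some} non-elementary acylindrical action with hyperfinite boundary action. Using entropy, we treat \emph{all} acylindrical actions, up to null sets.

\begin{theoremi}\label{thm:D}
If a countable group acts acylindrically on a countable connected hyperbolic graph $Y$, then its orbit equivalence relation on $\partial Y$ is measure-hyperfinite.
\end{theoremi}

Two natural statements are not proved here. We do not know whether Borel boundedness can be dropped from Theorem \ref{thm:C}; for free groups this is an instance of the question of \cite{JKL} on amenable treeable relations. Nor do we know whether the relations in Theorem \ref{thm:D} are always hyperfinite. A counterexample to either statement would be measure-hyperfinite without being hyperfinite.

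Section \ref{S.pre} contains the geometric lemmas. In \S\ref{S.Borel} we use them to construct Borel functions which take boundedly many values on large balls. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in \S\ref{S.main}, and Theorem \ref{thm:D} in \S\ref{S.acyl}.

\section{Preliminaries on hyperbolic graphs and groups}\label{S.pre}

Our reference for hyperbolicity is \cite{BH}. We identify a graph with its vertex set, and write $d$ for the path metric and $B(x,r)$ for closed balls. The Gromov product $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$ is non-negative and satisfies
\begin{equation}\label{eq:sum}
(y|z)_x+(x|z)_y=d(x,y).
\end{equation}
Given an integer $\delta\ge1$, a connected graph $Y$ is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\quad\text{for all }x,y,z,w\in Y.
\end{equation}
Fix such a graph and set
\[
L=8\delta+9 .
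\]
By the Morse lemma \cite[III.H.1.7]{BH}, there is $K=K(\delta)$ with the following property.
\begin{itemize}
\item[(M)] If $|i-j|\le d(u_i,u_j)\le L|i-j|$ for $0\le i,j\le n$, and $(u_0|u_n)_p\le2\delta$, then some $u_i$ belongs to $B(p,K)$.
\end{itemize}

For a probability measure $\lambda\in\Prob(Y)$, define the \emph{gain} from $u$ to $v$ as
\[
\beta_\lambda(u,v)=\sum_w\lambda(w)\big(d(u,w)-d(v,w)\big)=2\sum_w\lambda(w)(v|w)_u-d(u,v).
\]
Gains add along paths, and
\begin{equation}\label{eq:gain}
|\beta_\lambda(u,v)|\le d(u,v),\qquad|\beta_\lambda(u,v)-\beta_\mu(u,v)|\le\|\lambda-\mu\|_1\,d(u,v).
\end{equation}

\begin{lemma}\label{lem:descent}
For all $u,v,v'\in Y$ we have $(v|v')_u\ge\min\{\beta_\lambda(u,v),\beta_\lambda(u,v')\}-\delta$.
\end{lemma}

\begin{proof}
Let $t=(v|v')_u+\delta$. By \eqref{eq:hyp}, every $w$ satisfies $(v|w)_u\le t$ or $(v'|w)_u\le t$. We may assume that the former holds on a set of measure at least $1/2$. As $(v|w)_u\le d(u,v)$ for all $w$, we get $2\sum_w\lambda(w)(v|w)_u\le t+d(u,v)$, that is, $\beta_\lambda(u,v)\le t$.
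\end{proof}

Call $u$ \emph{$\lambda$-flat} if $\beta_\lambda(u,v)<3$ for all $v\in B(u,L)$.

\begin{lemma}\label{lem:flat}
Every nonempty finite set $F$ of $\lambda$-flat vertices contains a vertex $a$ such that
\[
d(c,c')\le|d(a,c)-d(a,c')|+2L+2\delta\quad\text{for all }c,c'\in F.
\]
\end{lemma}

\begin{proof}
For $u_1,u_2,u_3\in F$ and $\{i,j,k\}=\{1,2,3\}$, put $\ell_i=(u_j|u_k)_{u_i}$. We first show that $\min_i\ell_i<L$. Suppose not, and let $p_i$ be the vertex at distance $L$ from $u_i$ on a geodesic to one of the other two points. Then $(p_i|u_j)_{u_i}\ge L-\delta$ for both $j\ne i$. Consider
\[
W_i=\{w:(p_i|w)_{u_i}<L-2\delta\}.
\]
By \eqref{eq:hyp}, if $w\in W_i$ then $(u_j|w)_{u_i}<L-\delta$ for both $j\neq i$. A point of $W_i\cap W_j$ would thus give $d(u_i,u_j)<2L$ by \eqref{eq:sum}, whereas $d(u_i,u_j)=\ell_i+\ell_j\ge2L$. So the sets $W_i$ are disjoint, and one of them has measure at most $1/3$. For that $i$,
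\[
\beta_\lambda(u_i,p_i)\ge\tfrac43(L-2\delta)-L=3,
\]
contradicting flatness.

Now let $a,b\in F$ realize the diameter of $F$. For $c\in F$, the product $(a|b)_c$ is the smallest of the three products associated with $a,b,c$, so it is less than $L$. Hence $(c|b)_a\ge d(a,c)-L$ by \eqref{eq:sum}. Then \eqref{eq:hyp} yields $(c|c')_a\ge\min\{d(a,c),d(a,c')\}-L-\delta$, which is the desired inequality.
\end{proof}

Let $G$ be a hyperbolic group with finite symmetric generating set $S$, word length $|\cdot|$ and metric $d(g,h)=|g^{-1}h|$. We use the following standard facts. The amenable subgroups of $G$ are the virtually cyclic ones, including the finite ones, and there are countably many of them. The finite subgroups have order at most some $m_G$. An element $c$ of infinite order has positive stable length and lies in a unique maximal virtually cyclic subgroup $E(c)$, which is its own normalizer and contains the centralizer of $c$. The group $G$ is \emph{non-elementary} if it is not virtually cyclic.

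Given an action $G\acts X$, write $G_x$ for the stabilizer of $x$ and $\Sigma_x(a)=G_x\cap B(e,a)$. Call $x$ \emph{$a$-thin} if $\Sigma_x(a)$ contains an element of infinite order.

\begin{lemma}\label{lem:stab}
Suppose that all stabilizers of $G\acts X$ are virtually cyclic.
\begin{enumerate}[label=(\arabic*)]
\item For every $a$ there is a finite $F\subseteq G$ such that $y\in Fx$ whenever $x,y$ are $a$-thin points of the same orbit.
\item If $x$ is not $2a$-thin, then $|\Sigma_x(a)|\le m_G$.
\item If $G$ is non-elementary and $x\in X$, there is $k$ such that, for every $t$, the map $g\mapsto g^{-1}y$ is at most $k$-to-one on $B(e,t)$ for some $y\in Gx$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y=gx$, and let $c\in\Sigma_x(a)$ and $c'\in\Sigma_y(a)$ have infinite order. Since $gcg^{-1}$ and $c'$ belong to $G_y$, we have $gE(c)g^{-1}=E(c')$. For each of the finitely many pairs $(c,c')$, this confines $g$ to one left coset of $E(c)$, and so to finitely many left cosets of $\langle c\rangle\le G_x$.

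(2) We may assume that $G_x$ is infinite, so it maps with finite kernel onto $\Zb$ or the infinite dihedral group. The elements of $\Sigma_x(a)$ and their pairwise products have finite order. Their images therefore lie in a subgroup of order at most $2$, and $\Sigma_x(a)$ lies in a finite subgroup.

(3) Let $H\le G_x$ be trivial or infinite cyclic, of finite index $k$. Only finitely many $h\in H$ have a conjugate in $B(e,2t)$. For such an $h\ne e$, the set $\{g:|ghg^{-1}|\le2t\}$ is a finite union of cosets of the centralizer of $h$, which has infinite index. By B.~H.~Neumann's lemma these cosets do not cover $G$, so $gHg^{-1}\cap B(e,2t)=\{e\}$ for some $g$. Then $y=gx$ is as required.
\end{proof}

\section{Borel Contracting Functions}\label{S.Borel}

The Schreier graph of a non-free action is only a quotient of a hyperbolic graph. The next definition accommodates this.

\begin{definition}
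Let $V$ be a Borel graph of degree at most $\Delta$ whose components are $\delta$-hyperbolic. Let a countable group $\Gamma$ act freely on $V$ by Borel automorphisms of the graph, with a Borel transversal. We call the quotient map $\pi\colon V\to X=\Gamma\backslash V$ a \emph{hyperbolic cover}. A \emph{field} is a $\Gamma$-equivariant Borel assignment, to each $v\in V$, of a probability measure $\lambda_v$ on the component of $v$.
\end{definition}

We give $X$ the quotient graph structure, with path metric $\rho$. Thus $\pi$ maps $B(v,r)$ onto $B(\pi v,r)$. There are two cases of interest. In the first, $\Gamma$ is trivial. In the second, $\Gamma=G$ is a hyperbolic group with a Borel action on $X$, and $V=G\times X$ has edges $(g,x)\sim(gs,x)$ for $s\in S$. Here $h(g,x)=(hg,hx)$ and $\pi(g,x)=g^{-1}x$, and the quotient is the Schreier graph. A Borel map $\mu\colon X\to\Prob(G)$ then defines a field by
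\begin{equation}\label{eq:field}
\lambda_{(g,x)}=g\mu_{g^{-1}x}\in\Prob(G\times\{x\}).
\end{equation}

The following is a quantitative form of \cite[Lemma 8.3]{CJMST}. Its proof is the semi-kernel construction of Chv\'atal and Lov\'asz \cite{CL}.

\begin{lemma}\label{lem:kernel}
Let $X$ be a Borel graph of bounded degree, let $t\colon X\to X$ be Borel with $\sup_x\rho(x,tx)<\infty$, and let $n\ge1$. There is a Borel map $\varphi\colon X\to X$ such that, for every $x$, we have $\varphi(x)\in\{x,tx,\dots,t^{2n}x\}$ and $\varphi$ takes at most two values on $\{x,tx,\dots,t^nx\}$.
\end{lemma}

\begin{proof}
Draw an arrow from $x$ to $t^ix$ whenever $1\le i\le n$ and $t^ix\ne x$. The resulting graph has bounded degree, hence a proper Borel coloring with finitely many colors \cite{KST}. Going through the colors in increasing order, put $x$ in $H'$ if no arrow leads from $x$ to a point already in $H'$. Every point outside $H'$ has an arrow to $H'$, and arrows within $H'$ increase the color. Going through the colors in decreasing order, put $x\in H'$ in $H$ if no arrow leads from $x$ to a point already in $H$. No arrow joins two points of $H$, and every point reaches $H$ along at most two arrows.

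Let $\varphi(x)$ be the first term of $x,tx,t^2x,\dots$ in $H$. The set $\{x,\dots,t^nx\}$ contains at most one point of $H$. On this set $\varphi$ is equal either to that point or to $\varphi(t^nx)$.
\end{proof}

Say that a field $\lambda$ is \emph{$r$-good} at $o\in V$ if
\[
\|\lambda_u-\lambda_o\|_1\le1/L\quad\text{for all }u\in B(o,4Lr).
\]
This depends only on $\pi o$, so we also speak of $\lambda$ being $r$-good at a point of $X$.

\begin{proposition}\label{prop:contract}
There is $N=N(\delta,\Delta)$ with the following property. For every hyperbolic cover $\pi\colon V\to X$, every field $\lambda$ and every integer $r\ge4L+4\delta$, there is a Borel map $f\colon X\to X$ such that
\begin{enumerate}[label=(\arabic*)]
\item $\rho(x,f(x))\le9Lr$ for all $x\in X$;
\item $|f(B(x,r))|\le N$ whenever $\lambda$ is $r$-good at $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be the $\Gamma$-invariant Borel set of those $u\in V$ such that $\beta_{\lambda_u}(u,v)<2$ for all $v\in B(u,L)$. Put $Tu=u$ for $u\in Z$. For $u\notin Z$, choose $Tu\in B(u,L)$ with $\beta_{\lambda_u}(u,Tu)\ge2$. Making this choice on a transversal, we obtain an equivariant Borel map $T\colon V\to V$. It induces a map $t\colon X\to X$.

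Set $n=2r+3\delta+1\le3r$, and let $\varphi$ be given by Lemma \ref{lem:kernel}. By \cite{KST}, there is a Borel set $D\subseteq\pi(Z)$ which is maximal among the subsets of $\pi(Z)$ whose points are at distance more than $r$ from each other. Choose a Borel map $\psi\colon\pi(Z)\to D$ moving points by at most $r$, and define
\[
f(x)=\begin{cases}\psi(t^nx)&\text{if }t^nx\in\pi(Z),\\ \varphi(t^nx)&\text{otherwise.}\end{cases}
\]
Then $\rho(x,f(x))\le3nL\le9Lr$. Suppose that $\lambda$ is $r$-good at $o\in V$, and write $\beta=\beta_{\lambda_o}$. We count the values $f(\pi u)$ for $u\in B(o,r)$.

\emph{Case 1: $T^nu\in Z$.} As $Z$ is invariant, $f(\pi u)\in D$ has a lift in $Z$ within distance $r$ of $T^nu$. This lift lies in $B(o,2r+nL)\subseteq B(o,4Lr)$, so it is $\lambda_o$-flat by \eqref{eq:gain}. Fix one such lift for each value. These lifts are at distance more than $r$ from each other. By Lemma \ref{lem:flat}, their distances from one of them differ pairwise by more than $r-2L-2\delta\ge r/2$. Since those distances lie in $[0,8Lr]$, there are at most $16L+1$ values in this case.

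\emph{Case 2: $T^nu\notin Z$.} None of the points $u_i=T^iu$, for $0\le i\le n$, lies in $Z$. Hence \eqref{eq:gain} gives $\beta(u_i,u_{i+1})\ge1$, and consequently
\[
|i-j|\le d(u_i,u_j)\le L|i-j|,\qquad\beta(o,u_n)\ge n-r.
\]
Fix one $u^*$ falling under this case, and put $v^*=T^nu^*$ and $\ell=r+2\delta+1$. As $d(o,v^*)\ge n-r>\ell$, there is a vertex $p$ at distance $\ell$ from $o$ on a geodesic to $v^*$.

For any $u$ in this case, Lemma \ref{lem:descent} gives $(u_n|v^*)_o\ge n-r-\delta=\ell$. Since $(p|v^*)_o=\ell$, it follows that $(p|u_n)_o\ge\ell-\delta$. By \eqref{eq:sum} we obtain
\[
(o|u_n)_p\le\delta,\qquad(o|u)_p\ge\ell-r>2\delta.
\]
Now \eqref{eq:hyp} forces $(u|u_n)_p\le2\delta$, and by (M) some $u_i$ lies in $B(p,K)$. Thus $t^n(\pi u)\in\{y,ty,\dots,t^ny\}$ for some $y\in\pi(B(p,K))$. By the choice of $\varphi$, there are at most $2|B(p,K)|$ values in this case. This number is bounded in terms of $\delta$ and $\Delta$.
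\end{proof}

\section{Hyperfiniteness and Borel Asymptotic Dimension}\label{S.main}

A countable Borel equivalence relation $E$ on $X$ is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. It is \emph{$\nu$-hyperfinite} if this holds on a $\nu$-conull Borel set, and \emph{measure-hyperfinite} if it is $\nu$-hyperfinite for all Borel probability measures $\nu$. Following \cite{BJ}, $E$ is \emph{Borel bounded} if for each Borel $\alpha\colon X\to\Nb^\Nb$ there is a Borel $\omega\colon X\to\Nb^\Nb$ such that $\omega(x)$ eventually dominates $\alpha(x)$ for all $x$, and $\omega(x)$ eventually agrees with $\omega(y)$ whenever $xEy$.

\begin{definition}[\cite{JKL,NV2}]\label{def:amen}
$E$ is \emph{amenable} if there are Borel families $\nu^n_x\in\Prob([x]_E)$ with $\|\nu_x^n-\nu_y^n\|_1\to0$ whenever $xEy$. A Borel graph is \emph{u-amenable} if its connectedness relation has such families for which the convergence is uniform over all edges $(x,y)$.
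\end{definition}

Hyperfinite relations are amenable \cite{JKL} and Borel bounded \cite{BJ}. A continuous action $G\acts X$ is \emph{topologically amenable} if, for each compact $C\subseteq X$, there are continuous maps $\mu^n\colon X\to\Prob(G)$ with $\sup_{x\in C}\|\mu^n_{gx}-g\mu^n_x\|_1\to0$ for all $g\in G$. Such an action has amenable stabilizers. If $X$ is compact, pushing $\mu^n_x$ forward under $g\mapsto g^{-1}x$ shows that the Schreier graph is u-amenable. The boundary action of a hyperbolic group is topologically amenable (\cite{Adams}, \cite[Appendix B]{ADR}).

For a locally finite Borel graph $X$, the \emph{Borel asymptotic dimension} $\asdim_BX$ is the least $q$ such that, for every $r$, some Borel equivalence relation with classes of uniformly bounded diameter has at most $q+1$ classes meeting any ball of radius $r$. Dropping the word ``Borel'' defines $\asdim X$. The dimension of an action is that of its Schreier graph. We need two results on locally finite Borel graphs from \cite[Theorems 1.1 and 7.3]{CJMST}.
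\begin{itemize}
\item[(D1)] If $\asdim_BX<\infty$, then $\asdim_BX=\asdim X$.
\item[(D2)] An increasing union of graphs of finite Borel asymptotic dimension has a hyperfinite connectedness relation.
\end{itemize}

\begin{theorem}\label{thm:graphs}
A Borel graph of bounded degree whose components are all $\delta$-hyperbolic has finite Borel asymptotic dimension if and only if it is u-amenable.
\end{theorem}

\begin{proof}
Suppose that the graph is u-amenable, and take $\Gamma$ trivial. For each $r$ there is a field which is $r$-good everywhere. The fibers of the map in Proposition \ref{prop:contract} then show that the dimension is at most $N-1$.

The converse is standard and does not use hyperbolicity. Suppose that the dimension is less than $N$. Take a witnessing equivalence relation for radius $r+1$, and a Borel selector $f$ for it. Put $A_x(j)=f(B(x,j))$, and let $\nu_x$ be the average over $1\le j\le r$ of the uniform measures on the sets $A_x(j)$. If $x,y$ are adjacent, then $A_x(j-1)\subseteq A_y(j)\subseteq A_x(j+1)$. Hence $A_x(j)=A_y(j)$ for all but at most $2N$ values of $j$, and $\|\nu_x-\nu_y\|_1\le4N/r$.
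\end{proof}

For the rest of the section, $G\acts X$ is a Borel action of a hyperbolic group with amenable stabilizers. We regard $X$ as a Schreier graph, with the cover $G\times X$ from \S\ref{S.Borel}. The stabilizers must be dealt with twice: to produce fields, and to compute the dimension.

\begin{lemma}\label{lem:lift}
Given Borel families $\nu^n_x\in\Prob(Gx)$, there are Borel maps $\mu^n\colon X\to\Prob(G)$ and numbers $\varepsilon_n\to0$ such that
\[
\|\mu^n_{sx}-s\mu^n_x\|_1\le\|\nu^n_{sx}-\nu^n_x\|_1+\varepsilon_n\quad\text{for all }x\in X,\ s\in S.
\]
\end{lemma}

\begin{proof}
If $G_x$ is finite, put $\mu^n_x(g)=\nu^n_x(g^{-1}x)/|G_x|$. Then $\|\mu^n_{sx}-s\mu^n_x\|_1=\|\nu^n_{sx}-\nu^n_x\|_1$. If $G_x$ is infinite, its limit set is a pair $\{\xi,\eta\}\subseteq\partial G$, which depends on $x$ in a Borel and equivariant way. Put $\mu_x^n=\frac12(b^n_\xi+b^n_\eta)$, where the maps $b^n$ witness the topological amenability of $G\acts\partial G$.
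\end{proof}

The next lemma is related to Kasprowski's theorem on quotients by finite groups \cite{Kas}. We need a bound which is uniform over all orbits, including those with infinite stabilizers.

\begin{lemma}\label{lem:dim}
If $\asdim X<\infty$, then $\asdim X\le\asdim G$. Equality holds if moreover $G$ is non-elementary and $X\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $q=\asdim G$. An \emph{$r$-chain} is a finite sequence with consecutive distances at most $r$. Call a set \emph{$(r,R)$-colorable} if it has a coloring with $q+1$ colors in which all monochromatic $r$-chains have diameter at most $R$. A space has dimension at most $q$ exactly when for each $r$ it is $(r,R)$-colorable for some $R$ (see \cite[\S2]{CJMST}). Choose $C(t)$ such that $G$ is $(t,C(t))$-colorable. We use the usual union principle.
\begin{itemize}
\item[(U)] If $A$ is $(r,R)$-colorable and $B$ is $(R+2r,R')$-colorable, then $A\cup B$ is $(r,R'+2R+2r)$-colorable.
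\end{itemize}
Indeed, use the coloring of $B$ on $B$, and that of $A$ elsewhere. If a monochromatic $r$-chain meets $B$, its points in $B$ form an $(R+2r)$-chain, and each of its other points is within $R+r$ of one of them.

For $a\le b$, let $X(a,b)=\{x:\Sigma_x(a)=\Sigma_x(b)\}$.

\begin{claim}
For all $r$ and $a$ there are $R$ and $b\ge a$ such that $X(a,b)$ is $(r,R)$-colorable.
\end{claim}

\begin{proof}
Let $k=\asdim X$. Put $R_{-1}=0$ and
\[
R_j=C(R_{j-1}+2r+a)+2R_{j-1}+2r\quad\text{for }0\le j\le k.
\]
Partition $X$ into sets $U_0,\dots,U_k$ in each of which all $R_k$-chains have diameter at most some $D$. Set $b=\max\{a,3D\}$.

Let $P$ be a maximal subset of $U_j\cap X(a,b)$ connected by $R_k$-chains, and fix $x\in P$. For $y\in P$ choose $\sigma(y)\in B(e,D)$ with $\sigma(y)^{-1}x=y$. Given $y,y'\in P$, take $g$ with $gy=y'$ and $|g|=\rho(y,y')\le D$. The element $h=\sigma(y')^{-1}\sigma(y)$ also sends $y$ to $y'$, so $g^{-1}h\in\Sigma_y(3D)\subseteq\Sigma_y(a)$. Therefore
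\[
\rho(y,y')\le d(\sigma(y),\sigma(y'))\le\rho(y,y')+a.
\]
Pulling back colorings of $G$ to each such $P$, we see that $U_j\cap X(a,b)$ is $(t,C(t+a))$-colorable for every $t\le R_k$. By (U) and induction on $j$, the set $(U_0\cup\dots\cup U_j)\cap X(a,b)$ is $(r,R_j)$-colorable.
\end{proof}

Fix $r$ and let $m=m_G$. Applying the claim and (U) alternately, we find $0=a_0\le a_1\le\dots\le a_m$ and $R$ such that $\bigcup_{i<m}X(a_i,a_{i+1})$ is $(r,R)$-colorable. A point $x$ outside this union has $|\Sigma_x(a_m)|>m$, so it is $2a_m$-thin by Lemma \ref{lem:stab}(2). By Lemma \ref{lem:stab}(1), such points form a set of uniformly bounded diameter in each orbit. One more application of (U) proves that $\asdim X\le q$.

For the reverse inequality, color $X$ with $\asdim X+1$ colors so that monochromatic $r$-chains have diameter at most $R$. Pull this coloring back to $B(e,t)$ along the $1$-Lipschitz map given by Lemma \ref{lem:stab}(3). A monochromatic $r$-chain in $B(e,t)$ has at most $k|B(e,R)|$ distinct points, where $k$ is the constant of that lemma. Its diameter is thus bounded independently of $t$. By compactness, $G$ itself has such a coloring.
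\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Assume (1). By Lemma \ref{lem:lift} and \eqref{eq:field}, for every $r$ there is a field which is $r$-good everywhere. Proposition \ref{prop:contract} then gives (2). The implication from (2) to (1) was shown in the proof of Theorem \ref{thm:graphs}.

Recall that $\asdim G=\dim\partial G+1<\infty$ \cite{BL}. The equivalence of (2) and (3), and the statement about equality, now follow from (D1) and Lemma \ref{lem:dim}. Topologically amenable actions on compact metrizable spaces have amenable stabilizers and satisfy (1). Taking $X=\partial G$ proves Theorem \ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
In both items only the ``if'' direction needs proof. We first find fields $\lambda^n$ and a Borel map $\omega\colon X\to\Nb^\Nb$ such that
\begin{enumerate}[label=(\roman*)]
\item $\omega(x)$ and $\omega(y)$ eventually agree whenever $xEy$;
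\item for each $x$ and all large $k$, the field $\lambda^{\omega(x)(k)}$ is $k$-good at $x$.
\end{enumerate}
In (1), amenability and Lemma \ref{lem:lift} provide fields $\lambda^n$ such that, for all $x$ and $k$, the field $\lambda^n$ is $k$-good at $x$ for every $n$ beyond a least threshold $\alpha(x)(k)$. Apply Borel boundedness to $\alpha$.

In (2), we use that a continuous action on a Polish space with amenable stabilizers and measure-hyperfinite orbit relation is topologically amenable (\cite{CFW} and \cite[Appendix A]{FKSV}). Write $X$ as an increasing union of compact sets $C_k$. Choose $\lambda^k$ to be $k$-good on $C_k$, and put $\omega(x)(k)=k$.

Let $X_m$ be the set of $x$ for which (ii) holds for all $k\ge m$. Let $\cG_m$ be the graph on $X$ consisting of the Schreier edges between points $x,y\in X_m$ with $\omega(x)(k)=\omega(y)(k)$ for all $k\ge m$. These graphs increase to the Schreier graph. By (D2), it suffices to show that $\asdim_B\cG_m<N$.

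Fix $k\ge\max\{m,4L+4\delta\}$. Let $f_n$ be the map given by Proposition \ref{prop:contract} for $\lambda^n$ and $r=k$, and put $h(x)=f_{\omega(x)(k)}(x)$. Since $\omega(\cdot)(k)$ is constant on the components of $\cG_m$, the map $h$ takes at most $N$ values on each $\cG_m$-ball of radius $k$. Its fibers have at most $|B(e,9Lk)|$ points. Consider the equivalence relation generated by the pairs which have the same image under $h$ and $\cG_m$-distance at most $2k$. Its classes have uniformly bounded $\cG_m$-diameter, and each $\cG_m$-ball of radius $k$ meets at most $N$ of them.
\end{proof}

\section{Acylindrical Actions}\label{S.acyl}

Now let $G$ be any countable group acting on a countable connected $\delta$-hyperbolic graph $Y$, which need not be locally finite. We assume that the action is \emph{acylindrical}: for every $\varepsilon$ there are $R(\varepsilon)$ and $M(\varepsilon)$ such that, if $d(a,b)\ge R(\varepsilon)$, at most $M(\varepsilon)$ elements move both $a$ and $b$ by at most $\varepsilon$.

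Fix $o\in Y$, and write $O(1)$ for quantities bounded in terms of $\delta$. The boundary $\partial Y$ is Polish. Gromov products extend to it by taking lower limits, and \eqref{eq:sum} and \eqref{eq:hyp} persist up to $O(1)$. Let $\partial^2Y$ be the set of ordered pairs of distinct boundary points.

\begin{lemma}\label{lem:acyl}
\begin{enumerate}[label=(\arabic*)]
\item For compact $C\subseteq\partial Y$ and $R>0$, only finitely many $g\in G$ satisfy $d(o,go)\le R$ and $gC\cap C\ne\emptyset$.
\item There are Borel maps $\mu^k\colon\partial^2Y\to\Prob(G)$ such that $\sup_x\|\mu^k_{hx}-h\mu^k_x\|_1\to0$ for every $h\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given an integer $t$, compactness provides finitely many vertices $p_i$ with $d(o,p_i)=t$ such that every $\xi\in C$ has $(p_i|\xi)_o\ge t-O(1)$ for some $i$. Suppose that $d(o,go)\le R$ and that $\xi,g\xi\in C$ correspond to $p_i,p_j$. Then $(gp_i|p_j)_o\ge t-R-O(1)$, so $d(gp_i,p_j)\le3R+O(1)$. If $g,h$ give the same pair $(i,j)$, then $h^{-1}g$ moves both $o$ and $p_i$ by at most $6R+O(1)$. For large $t$, acylindricity applies.

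(2) Distinct boundary points are joined by a $(1,O(1))$-quasi-geodesic. Hence there is $c=O(1)$ such that, for every $x=(\xi,\eta)\in\partial^2Y$, the set $Y_x=\{y:(\xi|\eta)_y\le c\}$ is unbounded and admits a function $\tau\colon Y_x\to\mathbb R$ with
\[
|\tau(y)-\tau(y')|=d(y,y')+O(1).
\]
Take $\varepsilon$ large in terms of $\delta$, and enumerate the pairs $(a,b)\in Y^2$ with $d(a,b)\ge R(\varepsilon)$. Given $x$, take the first pair for which
\[
\Omega_x=\{g\in G:ga,gb\in Y_x\}
\]
is nonempty. This pair depends only on the orbit of $x$, and $\Omega_{hx}=h\Omega_x$.

For $g\in\Omega_x$ we have $\tau(gb)-\tau(ga)=\pm d(a,b)+O(1)$. If $g,g'$ give the same sign and $|\tau(ga)-\tau(g'a)|\le1$, then $g^{-1}g'$ moves $a$ and $b$ by at most $\varepsilon$. So each unit interval contains $\tau(ga)$ for at most $2M(\varepsilon)$ elements $g\in\Omega_x$. We can therefore define $\mu^k_x$ by normalizing the summable function $g\mapsto1_{\Omega_x}(g)e^{-d(o,ga)/k}$. The measures $\mu^k_{hx}$ and $h\mu^k_x$ differ pointwise by a factor of at most $e^{2d(o,ho)/k}$.
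\end{proof}

We shall transfer amenability from pairs to single points. If the orbit relation were not measure-hyperfinite, some reversible walk on the orbits would have a spectral gap. The steps of this walk carry little information, per unit of time, about its starting point. Two independent boundary points then have a good chance of taking the same steps, which is incompatible with Lemma \ref{lem:acyl}(2). The last part of the argument adapts Kuhn's proof that amenable actions are tempered \cite{Kuhn} and Avez's comparison of entropy with spectral radius \cite{Avez}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose that the orbit relation is not $\nu$-hyperfinite. Replace $\nu$ with $\sum_{k\ge0}2^{-k-1}\gamma^{*k}*\nu$, where $\gamma\in\Prob(G)$ has full support. Then $\nu$ is quasi-invariant, and each Radon--Nikodym derivative $r_g=d(g^{-1}_*\nu)/d\nu$ is bounded above and away from zero. Discarding the countable invariant set of atoms, we may assume that $\nu$ is atomless. We ignore invariant null sets, so $r_{hg}(z)=r_h(gz)r_g(z)$, and $r_g(z)=1$ if $gz=z$. Give the point $gz$ of the orbit of $z$ the weight $r_g(z)$.

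\emph{Step 1: a walk with a spectral gap.}
Increasing unions of $\nu$-hyperfinite relations are $\nu$-hyperfinite \cite{KM}. So there is a finite symmetric set $S\ni e$ whose Schreier graph on $\partial Y$ is not $\nu$-hyperfinite. By Kaimanovich's isoperimetric criterion (\cite{Kai97}, see also \cite{Marks}), there are a Borel set $A$ of positive measure and $\kappa>0$ with the following property: for every finite subset $F$ of $A$ contained in one orbit, the weight of $(SF\cap A)\setminus F$ is at least $\kappa$ times that of $F$. Rescale $\nu$ so that $\nu(A)=1$.

For $s\in S\setminus\{e\}$ and $z,sz\in A$, put
\[
p(z,s)=\frac{\min\{1,r_s(z)\}}{2|S|}.
\]
For $z\in A$, define $p(z,e)$ so that $\sum_sp(z,s)=1$. In all other cases put $p(z,s)=0$. Then
\begin{equation}\label{eq:balance}
p(z,s)=r_s(z)\,p(sz,s^{-1}).
\end{equation}
Let $a(z,s)=\big(p(z,s)p(sz,s^{-1})\big)^{1/4}$, and define a symmetric matrix $P_z$ on $G$ whose only nonzero entries are
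\[
P_z(g,sg)=a(gz,s)^2\qquad(s\in S).
\]
This is the symmetrized transition matrix of a walk on $\{g:gz\in A\}$, reversible for the weights $r_g(z)$, whose nonzero transition probabilities are bounded below. The isoperimetric inequality lifts to this set: for a finite subset $F$, apply it to the level sets of $y\mapsto|\{g\in F:gz=y\}|$. Cheeger's inequality \cite[Theorem 6.7]{LP} therefore gives $\theta<1$ such that
\begin{equation}\label{eq:gap}
\|P_z\|_{\ell^2(G)\to\ell^2(G)}\le\theta\quad\text{for almost every }z.
\end{equation}

Let $z_0$ have law $\nu|_A$. Inductively, choose $s_n$ with law $p(z_{n-1},\cdot)$, and put $z_n=s_nz_{n-1}$ and $g_n=s_n\cdots s_1$. By \eqref{eq:balance}, this process is stationary and reversible: $(z_0,s_1,\dots,s_n)$ has the same law as $(z_n,s_n^{-1},\dots,s_1^{-1})$.

\emph{Step 2: entropy.}
Let $\cF_n=\sigma(s_n,s_{n+1},\dots)$. We show that, after shrinking $A$, the conditional Shannon entropies satisfy
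\begin{equation}\label{eq:entropy}
H(s_1\mid\cF_2)=H(s_1\mid z_0).
\end{equation}

For fixed $g$, we have $\Pb(g_n=g)=\int P_z^n(e,g)r_g(z)^{1/2}\,d\nu(z)\to0$ by \eqref{eq:gap}. With probability as close to $1$ as we like, uniformly in $n$, both $z_0$ and $z_n$ lie in a fixed compact set. Lemma \ref{lem:acyl}(1) thus implies that $d(o,g_no)\to\infty$ in probability.

By reversibility, the variables $(g_n^{-1}o|z_0)_o$ and $(o|z_0)_{g_n^{-1}o}$ have the same law. Their sum is $d(o,g_no)+O(1)$. Consequently, for every $t$,
\[
\liminf_n\Pb\big((g_n^{-1}o|z_0)_o\ge t\big)\ge\tfrac12.
\]
Let $\zeta_n$ be the conditional law of $z_n$ given $\cF_{n+1}$, and let $z_0'$ be a conditionally independent copy of $z_0$ given $\cF_1$. Since $g_n$ is $\cF_1$-measurable, Cauchy--Schwarz and hyperbolicity give $\Pb((z_0|z_0')_o\ge t-O(1))\ge1/4$ for every $t$. Hence $\Pb(z_0=z_0')\ge1/4$. Writing $m_n=\zeta_n(\{z_n\})$, we conclude that $m_0>0$ with positive probability.

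Given $z_1$, the step $s_1$ is independent of $\cF_2$ and equals $s$ with probability $p(z_1,s^{-1})$. Let $b(s)=\Pb(s_1=s\mid\cF_2)$. As $z_0=s_1^{-1}z_1$, Bayes' formula gives
\begin{equation}\label{eq:bayes}
m_0=m_1\,\frac{p(z_1,s_1^{-1})}{b(s_1)}\quad\text{almost surely.}
\end{equation}
In particular the event $\{m_0>0\}$ is shift-invariant. An invariant event of a stationary Markov chain has the form $\{z_0\in A'\}$, where $A'$ is invariant under the walk. Replace $A$ with $A'$ and rescale $\nu$. This preserves \eqref{eq:gap}, and now $m_0>0$ almost surely.

By \eqref{eq:bayes}, the function $\log m_0-\log m_1$ is integrable, with mean $H(s_1\mid\cF_2)-H(s_1\mid z_1)$. It is the coboundary of a finite measurable function, so its mean is zero. Since $H(s_1\mid z_1)=H(s_1\mid z_0)$ by reversibility, \eqref{eq:entropy} follows.

\emph{Step 3: pairs of boundary points.}
For a word $w\in S^n$, let $p(z,w)$ and $a(z,w)$ be the products of $p$ and $a$ along the trajectory from $z$ with steps $w$. Let $r_w$ be the derivative of the corresponding group element. By \eqref{eq:balance}, $a(z,w)=p(z,w)^{1/2}r_w(z)^{-1/4}$. Consider
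\[
J_n=\sum_{w\in S^n}\Big(\int a(z,w)r_w(z)^{1/2}\,d\nu(z)\Big)^2 .
\]
Let $W=(s_1,\dots,s_n)$ and $\bar p(w)=\Pb(W=w)$. Reversibility gives $\Eb\log r_W(z_0)=0$. By the Cauchy--Schwarz and Jensen inequalities,
\[
J_n\ge\bigg(\Eb\bigg[\Big(\frac{\bar p(W)}{p(z_0,W)}\Big)^{1/2}r_W(z_0)^{1/4}\bigg]\bigg)^2\ge\exp\big(nH(s_1\mid z_0)-H(W)\big).
\]
Since $H(W)/n\to H(s_1\mid\cF_2)$, equation \eqref{eq:entropy} implies that
\begin{equation}\label{eq:lower}
J_n\ge e^{-o(n)}.
\end{equation}

The measure $\nu^2=\nu\times\nu$ is carried by $\partial^2Y$, since $\nu$ is atomless. For $x=(z,z')$, put $r_g(x)=r_g(z)r_g(z')$ and $Q_x(g,sg)=a(gz,s)a(gz',s)$. The matrix $Q_x$ is non-negative and bounded entrywise by $\frac12(P_z+P_{z'})$, so $\|Q_x\|\le\theta$. With $\mu^k$ as in Lemma \ref{lem:acyl}(2), define
\[
F_x(g)=1_{A\times A}(gx)\,\big(r_g(x)\,\mu^k_{gx}(g)\big)^{1/2}.
\]
Changing variables to $y=gx$, we find $\int\|F_x\|_2^2\,d\nu^2(x)=1$, and
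\begin{align*}
\theta^n&\ge\int\langle Q_x^nF_x,F_x\rangle\,d\nu^2(x)\\
&=\sum_{h\in G}\int Q^n_y(e,h)\,r_h(y)^{1/2}\sum_{g\in G}\big(\mu^k_y(g)\,\mu^k_{hy}(hg)\big)^{1/2}\,d\nu^2(y).
\end{align*}
Only finitely many $h$ contribute, and as $k\to\infty$ the inner sum tends to $1$ uniformly in $y$. The right-hand side therefore tends to $J_n$. Thus $J_n\le\theta^n$ for all $n$, contradicting \eqref{eq:lower}.
\end{proof}

\begin{thebibliography}{CJMST23}

\bibitem[Ada94]{Adams} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology 33 (1994).

\bibitem[ADR00]{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, with Appendix B by E. Germain, Monogr. Enseign. Math. 36, 2000.

\bibitem[Ave76]{Avez} A. Avez, \emph{Croissance des groupes de type fini et fonctions harmoniques}, Lecture Notes in Math. 532, Springer, 1976.

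\bibitem[BJ07]{BJ} C. M. Boykin and S. Jackson, \emph{Borel boundedness and the lattice rounding property}, Contemp. Math. 425 (2007).

\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BL08]{BL} S. Buyalo and N. Lebedeva, \emph{Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg Math. J. 19 (2008).

\bibitem[CL74]{CL} V. Chv\'atal and L. Lov\'asz, \emph{Every directed graph has a semi-kernel}, Lecture Notes in Math. 411, Springer, 1974.

\bibitem[CJMST23]{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023).

\bibitem[CFW81]{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981).

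\bibitem[DJK94]{DJK} R. Dougherty, S. Jackson and A. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994).

\bibitem[ET24]{ET} G. Elek and \'A. Tim\'ar, \emph{Uniform Borel amenability}, arXiv:2408.12565.

\bibitem[FKSV21]{FKSV} J. Frisch, A. Kechris, F. Shinko and Z. Vidny\'anszky, \emph{Realizations of countable Borel equivalence relations}, arXiv:2109.12486.

\bibitem[HSS20]{HSS} J. Huang, M. Sabok and F. Shinko, \emph{Hyperfiniteness of boundary actions of cubulated hyperbolic groups}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[JKL02]{JKL} S. Jackson, A. Kechris and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002).

\bibitem[Kai97]{Kai97} V. Kaimanovich, \emph{Amenability, hyperfiniteness, and isoperimetric inequalities}, C. R. Acad. Sci. Paris S\'er. I 325 (1997).

\bibitem[Kai04]{Kai04} V. Kaimanovich, \emph{Boundary amenability of hyperbolic spaces}, arXiv:math/0402353.

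\bibitem[Kar22]{Karp} C. Karpinski, \emph{Hyperfiniteness of boundary actions of relatively hyperbolic groups}, preprint, 2022.

\bibitem[Kas17]{Kas} D. Kasprowski, \emph{The asymptotic dimension of quotients by finite groups}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem[KM04]{KM} A. Kechris and B. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem[KST99]{KST} A. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999).

\bibitem[Kuh94]{Kuhn} M. G. Kuhn, \emph{Amenable actions and weak containment of certain representations of discrete groups}, Proc. Amer. Math. Soc. 122 (1994).

\bibitem[KOSS23]{KOSS} S. Kunnawalkam Elayavalli, K. Oyakawa, F. Shinko and P. Spaas, \emph{Hyperfiniteness for group actions on trees}, arXiv:2307.10964.

\bibitem[LP16]{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

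\bibitem[Mar]{Marks} A. Marks, \emph{A short proof of the Connes--Feldman--Weiss theorem}, unpublished note.

\bibitem[MS20]{MS} T. Marquis and M. Sabok, \emph{Hyperfiniteness of boundary actions of hyperbolic groups}, Math. Ann. 377 (2020).

\bibitem[NV23]{NV} P. Naryshkin and A. Vaccaro, \emph{Hyperfiniteness and Borel asymptotic dimension of boundary actions of hyperbolic groups}, arXiv:2306.02056.

\bibitem[NV25]{NV2} P. Naryshkin and A. Vaccaro, \emph{Hyper-u-amenability and hyperfiniteness of treeable equivalence relations}, arXiv:2507.07891.

\bibitem[Oya24]{Oya} K. Oyakawa, \emph{Hyperfiniteness of boundary actions of acylindrically hyperbolic groups}, Forum Math. Sigma 12 (2024).

\bibitem[PS21]{PS} P. Przytycki and M. Sabok, \emph{Unicorn paths and hyperfiniteness for the mapping class group}, Forum Math. Sigma 9 (2021).

\end{thebibliography}

\end{document}
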